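\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\h}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[NLS on the hyperbolic space at almost critical regularity]{On NLS at almost critical regularity on the hyperbolic space and in nonpositive curvature}
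\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the defocusing nonlinear Schr\"odinger equation is globally well-posed and scatters in $H^s$ for every $s$ above the scaling exponent, for every odd power $p\ge5$ on $\h^2$ and for the cubic power on $\h^3$. No symmetry is assumed. For the quintic equation on $\h^2$ and the cubic equation on $\h^3$ this gives $s>\frac12$, where earlier results required radial data and $s>\frac9{10}$ and $s>\frac{15}{16}$ respectively. We then extend the global well-posedness to all simply connected manifolds of nonpositive curvature and bounded geometry in the same dimensions. The proof rests on a Morawetz estimate that tests high frequency waves against the energy density of the low frequencies.
\end{abstract}

\maketitle

\section{Introduction}

We study the defocusing nonlinear Schr\"odinger (NLS) equation on the hyperbolic space,
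\begin{equation}\label{NLS}
\begin{cases}
i\partial_tu+\Delta u=|u|^{p-1}u, & t\in\R,\quad x\in\h^d,\\
u(0,x)=\phi(x),
\end{cases}
\end{equation}
for large data with no symmetry. Smooth solutions conserve the mass $\norm{u}_{L^2}^2$ and the energy
\[
E(u)=\int e(u)\,dx,\qquad e(u)=\tfrac12|\nabla u|^2+\tfrac1{p+1}|u|^{p+1}.
\]
At small scales the equation looks Euclidean, so the natural regularity threshold is
\[
s_c=\frac d2-\frac2{p-1}.
\]
We consider all polynomial powers that lie strictly between the mass-critical and the energy-critical ones. For $d\ge2$ these are
\begin{equation}\label{cases}
d=2,\quad p=5,7,9,\dots\qquad\text{and}\qquad d=3,\quad p=3,
\end{equation}
and then $\frac12\le s_c<1$. Our aim is global well-posedness and scattering in $H^s$ for all $s>s_c$.

We first recall what is known in $\R^d$. Bourgain \cite{B1,B2} went below the energy space with the high-low method. Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} combined the I-method with an interaction Morawetz estimate to prove scattering for the cubic equation in $\R^3$ when $s>\frac45$. Colliander, Grillakis and Tzirakis \cite{CGT} reached $s>1-\frac1{2p-5}$ in $\R^2$. These arguments bound an energy increment on many time intervals and add the results. The number of intervals is a fixed power of the frequency cutoff, and this keeps $s$ away from $s_c$. For the equations \eqref{cases}, Dodson \cite{D} removed this loss for radial data by means of long time Strichartz estimates. General data with $s>s_c$ were treated only very recently, by Su and Zhao \cite{SZ} in $\R^3$ and by Wang \cite{W} in $\R^2$.

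On $\h^d$ dispersion is stronger, and scattering in $H^1$ holds for all energy-subcritical powers. See Banica, Carles and Staffilani \cite{BCS} for radial data, Anker and Pierfelice \cite{AP} for small data, and Ionescu and Staffilani \cite{IS} in general. The energy-critical problem is treated in \cite{IPS,ZZZ}, and the radial mass-critical problem on $\h^3$ in \cite{WY}. Between the two conservation laws much less is known, because $\h^d$ has no Galilean invariance and its Fourier transform does not turn products into convolutions. Staffilani and Yu \cite{SY} adapted the high-low method to $\h^2$ using local smoothing and radial Sobolev embeddings. For radial data they obtained scattering when $p=3$ and $s>\frac34$, and when $p>3$ and $s>\frac{3p-6}{3p-5}$. They expected the symmetry assumption to be unnecessary. Ma \cite{Ma} treated the radial cubic equation on $\h^3$ for $s>\frac{15}{16}$.

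Our main result removes the symmetry and closes the gap to the scaling exponent. Put $q_0=\frac{2(d+2)}d$ and $q_c=\frac{(d+2)(p-1)}2$.

\begin{thm}\label{main}
Assume \eqref{cases} and let $s>s_c$. For every $\phi\in H^s(\h^d)$ the problem \eqref{NLS} has a global solution $u\in C(\R;H^s)$. It is unique among solutions that belong to $L^{q_0}_{t,x}\cap L^{q_c}_{t,x}$ on bounded time intervals, and
\begin{equation}\label{polybound}
\norm{u}_{L^{q_c}(\R\times\h^d)}\le C(1+\norm{\phi}_{H^s})^{C},\qquad C=C(d,p,s).
\end{equation}
The map $\phi\mapsto u$ is Lipschitz from bounded subsets of $H^s$ to $L^\infty(\R;H^s)$, and there are $u_\pm\in H^s(\h^d)$ such that
\[
\lim_{t\to\pm\infty}\norm{u(t)-e^{it\Delta}u_\pm}_{H^s}=0.
\]
\end{thm}

The geometric fact behind the proof is the convexity of the distance function. On bounded time intervals this is enough. A \emph{Cartan--Hadamard manifold of bounded geometry} is a complete simply connected Riemannian manifold with nonpositive sectional curvature, whose curvature tensor is bounded together with all its covariant derivatives.

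\begin{thm}\label{mainCH}
Assume \eqref{cases}, and let $X$ be a $d$-dimensional Cartan--Hadamard manifold of bounded geometry. Then \eqref{NLS}, posed on $X$, is globally well-posed in $H^s(X)$ for every $s>s_c$. More precisely, each $\phi\in H^s(X)$ gives a global solution, unique in the space $Y^s$ of Section \ref{secCH}. For every $T$ the solution map is Lipschitz from bounded subsets of $H^s$ to $C([-T,T];H^s)$.
\end{thm}

\begin{rmk}
For $(d,p)=(2,5)$, Theorem \ref{main} replaces the condition $s>\frac9{10}$ of \cite{SY} by $s>\frac12$. For $(d,p)=(3,3)$ it replaces the condition $s>\frac{15}{16}$ of \cite{Ma} by $s>\frac12$. Theorem \ref{mainCH} contains the global well-posedness statements of \cite{SZ,W} as its flat case. It assumes no symmetry of the metric, no model at infinity and no Strichartz estimates. The exponent $s_c$ is the natural limit, since the ill-posedness mechanism below $s_c$ is local in space; see \cite{CCT,BGT}.

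We do not reach the endpoint $s=s_c$, and we do not treat non-polynomial powers or the mass-critical cubic equation on $\h^2$. Theorem \ref{mainCH} makes no claim about scattering.
\end{rmk}

\begin{rmk}
Two ideas come from Su and Zhao \cite{SZ}. One is to pair high frequency waves with the low frequency \emph{energy}, instead of the mass. The other is to remove a polynomial loss by an induction on frequency. Wang \cite{W} pairs the energy with the high frequency momentum, as we do. Both papers work with Fourier supports and with products of translated frequency pieces, which are not available here. We replace these by weighted $L^2$ bounds for free waves and by an induction that merges time intervals. No result of \cite{SZ,W} is used.
\end{rmk}

\subsection{Blueprint of the proof}
Fix $\sigma$ between $s_c$ and $s$. Suppose that the part of $u$ above a frequency $N$ is as small as a free wave with $H^\sigma$ data, and that the part below $N$ has energy at most $N^{2-2\sigma}$. We show that the same holds with $N/2$ in place of $N$. For a smooth solution the assumption is true when $N$ is very large, so we can descend to a frequency that depends only on $\norm\phi_{H^s}$.

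The first ingredient is a local energy increment, Proposition \ref{local}. We call a time interval good at frequency $L$ if the part of $u$ above $L$ behaves there like a free wave, and if free waves above $L$ interact weakly with a local average of $|u|^{p-1}$. On a good interval the energy below a slightly larger frequency satisfies a local conservation law, with an error that is small by a factor close to $N^{-2\delta}$. Here $\delta>0$ is fixed.

The second ingredient is a Morawetz estimate, Proposition \ref{flux}. It says that a nearly conserved density which moves slowly can meet a fast free wave only for a short total time. The length of the time interval does not enter.

Together they show that $N^\delta$ consecutive good intervals form one good interval, at the cost of raising the frequency by a factor $N^{4\eps}$. The usual Morawetz estimate gives a first partition into $N^C$ good intervals. After about $C/\delta$ rounds a single interval remains, and $\eps$ can be taken as small as we like. This gives the global energy increment, Proposition \ref{global}.

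Section \ref{secprelim} collects the tools. Section \ref{secenergy} proves the energy increments and Section \ref{secmor} the Morawetz estimates. Theorem \ref{main} is proved in Section \ref{secgwp} and Theorem \ref{mainCH} in Section \ref{secCH}.

\section{Preliminaries}\label{secprelim}

\subsection{Notations}
Let $F(z)=|z|^{p-1}z$ and $b_c=\frac{d(p-1)}2$, so that $H^{s_c}\subset L^{b_c}$. We write $\norm\cdot_b$ for the $L^b$ norm in space. Let $D=(1-\Delta)^{1/2}$ and $\norm f_{H^s}=\norm{D^sf}_2$. The sharp spectral projections are
\[
\Pi_M=\mathbf 1_{[M,\infty)}(D),\qquad \Pi_M^\perp=1-\Pi_M,\qquad f_M=(\Pi_M-\Pi_{2M})f .
\]
Sums over $M$ run over $1,2,4,\dots$. A \emph{free wave} is a function $e^{it\Delta}f$. A \emph{smooth solution} lies in $C^\infty(\R;H^k)$ for all $k$. We write $\DD G=\int_{t_0}^te^{i(t-t')\Delta}G(t')\,dt'$, where $t_0$ is any point of the interval under consideration. Time intervals are compact unless we say otherwise, and implicit constants never depend on them.

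\subsection{Geometry of the domain}
Let $r=r(x,y)$ be the distance and $r_1=\min(r,1)$. For a function $k$ of $r$ we put $k*f(x)=\int k(r(x,y))f(y)\,dy$. The volume element of $\h^d$ in polar coordinates is $\sinh^{d-1}r\,dr\,d\omega$. If $a(x,y)=\Phi(r)$ with $\Phi$ smooth and even, then
\begin{equation}\label{hess}
\nabla_x^2a\text{ has eigenvalues }\Phi''\text{ and }\Phi'\coth r,\qquad
|\nabla_x\nabla_ya|\le|\Phi''|+\frac{|\Phi'|}{\sinh r}.
\end{equation}
An inequality such as $\nabla_x^2a\ge c$ is meant for quadratic forms, relative to the metric.

\begin{lem}\label{pointwise}
Let $0<\nu<1$ and $w=r_1^{-1-\nu}e^{-r}$. Let $\alpha_p=\frac{p-5}2$ if $d=2$ and $\alpha_p=0$ if $d=3$. If $v\in\bigcap_kH^k$, then
\[
|v|^{p-1}\lesssim\norm v_\infty^{\alpha_p}\;w*e(v).
\]
\end{lem}

\begin{proof}
Integrate along the geodesic rays from $x$ and average over their directions. For $d=2$ this gives
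\[
|v(x)|^{\frac{p+3}2}\lesssim\iint|v|^{\frac{p+1}2}|\nabla v|\,dr\,d\omega\lesssim\iint e(v)\,dr\,d\omega .
\]
For $d=3$, Cauchy--Schwarz on each ray gives
\[
|v(x)|^2\lesssim\iint(r^{1-\nu}+r^{1+\nu})|\nabla v|^2\,dr\,d\omega .
\]
Now use $dr\,d\omega=\sinh^{1-d}r\,dy$.
\end{proof}

\subsection{Tools}
\subsubsection{Local averages and heat-flow projections}
Fix a large constant $C_X$, depending on the exponential growth rate of the volume of balls. For $L\ge\frac12$ put
\[
\A_Lf=(L^de^{-C_XLr})*|f|.
\]
The inequalities of Young and H\"older and the triangle inequality give, for $1\le a\le b\le\infty$ (with $a<\infty$ in the second formula),
\begin{gather}
\norm{\A_Lf}_b\lesssim L^{\frac da-\frac db}\norm f_a,\qquad(\A_Lf)^a\lesssim\A_L(|f|^a),\label{A1}\\
\A_{L'}f\le(L'/L)^d\A_Lf\quad(L'\ge L),\qquad\A_{L'}\A_Lf\lesssim\A_Lf\quad(L'\ge2L).\label{A2}
\end{gather}

\begin{lem}\label{kernelavg}
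Let $0\le\alpha<d$ and $\lambda\ge0$, and let $\vartheta(r)>0$ satisfy $|\vartheta'|\le2\vartheta$. Then, in either variable,
\[
\A_L\big[(r_1+\lambda)^{-\alpha}\vartheta(r)\big]\lesssim(r_1+\lambda+L^{-1})^{-\alpha}\vartheta(r).
\]
\end{lem}

\begin{proof}
Let $z$ be the variable of integration. Since $\vartheta(r(z,y))\le e^{2r(x,z)}\vartheta(r(x,y))$, we may drop $\vartheta$ after halving $C_X$. Let $\varrho=\frac12\max(r_1(x,y),L^{-1})$. Where $r(z,y)\ge\varrho$ the function being averaged is at most $(\varrho+\lambda)^{-\alpha}$. On the ball $r(z,y)<\varrho$ the averaging kernel is $O(\varrho^{-d})$, and the function has integral $O(\varrho^d(\varrho+\lambda)^{-\alpha})$.
\end{proof}

As in \cite{LLOS,SY}, we build smooth frequency cutoffs from the heat flow. We need them to vanish to high order. For a large integer $m$ and $L\ge1$ let
\[
Q_L=(1-e^{\Delta/L^2})^m,\qquad P_L=1-Q_L .
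\]
As functions of $\lambda=\sqrt{-\Delta}$, these operators satisfy
\begin{equation}\label{symbols}
0\le Q_L\le\min(1,\lambda/L)^{2m},\qquad P_L\le me^{-\lambda^2/L^2},\qquad P_L\ge e^{-1}\ \text{ for }\lambda\le L .
\end{equation}
In particular, for $L\ge2$,
\begin{equation}\label{highcut}
\norm{Q_Lf}_2+\norm{\Pi_Lf}_2\lesssim L^{-2m}\norm{\Delta^mf}_2.
\end{equation}
For bounded $t$, the $k$-th derivatives of the heat kernel are $O(t^{-(d+k)/2}e^{-cr^2/t})$; see \cite{CLY}. Also $|\nabla e^{t\Delta}f|\le e^{Ct}e^{t\Delta}|\nabla f|$, since the Ricci curvature is bounded below \cite{BGL}. Hence
\begin{equation}\label{A3}
\begin{gathered}
|\nabla^kP_Lf|+|\nabla^ke^{\Delta/L^2}f|\lesssim_kL^k\A_Lf,\\
L^{-1}|P_L\Delta f|+|\nabla e^{\Delta/L^2}f|\lesssim\A_L|\nabla f|.
\end{gathered}
\end{equation}
If $f=\Pi_{2K}^\perp f$, then $f=e^{\Delta/K^2}\tilde f$, where $\tilde f$ is obtained from $f$ by a bounded spectral multiplier. Thus $|\nabla^kf|\lesssim K^k\A_K\tilde f$, and \eqref{A1} gives Bernstein's inequalities.

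\subsubsection{Strichartz estimates}
A pair $(q,b)$ is admissible if $(q,b)=(\infty,2)$, or if $2\le q<\infty$, $2<b<\infty$ and $\frac2q+\frac db\ge\frac d2$.

\begin{thm}[\cite{AP,IS}]\label{strichartz}
On $\h^d$, for admissible pairs $(q,b)$ and $(\tilde q,\tilde b)$,
\[
\norm{e^{it\Delta}f}_{L^q_tL^b_x}\lesssim\norm f_2,\qquad\norm{\DD G}_{L^q_tL^b_x}\lesssim\norm G_{L^{\tilde q'}_tL^{\tilde b'}_x}.
\]
\end{thm}

\subsubsection{The space $V^2$ and weighted norms}
For $\psi\in C(I;L^2)$ let
\[
\norm\psi_{V^2(I)}=\norm\psi_{L^\infty_tL^2_x}+\sup_{t_0<\dots<t_n}\Big(\sum_k\norm{e^{-it_k\Delta}\psi(t_k)-e^{-it_{k-1}\Delta}\psi(t_{k-1})}_2^2\Big)^{\frac12}.
\]
Bounded spectral multipliers are bounded on $V^2$. We measure the effect of a weight $U(t,x)\ge0$ on frequencies above $L$ by
\[
[U]_{I,L}=\sup\Big\{\int_I\!\int U|\psi|^2\,dx\,dt:\ \psi=\Pi_L\psi,\ \norm\psi_{V^2(I)}\le1\Big\}.
\]
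This is subadditive in $U$ and in $I$, and $[U]_{I,L}\le[U]_{I,1}\le\norm U_{L^1_tL^\infty_x}$. The next lemma is standard \cite{KT,HHK}, and we include its short proof.

\begin{lem}\label{V2}
\begin{enumerate}
\item If $\norm\psi_{V^2(I)}\le1$, then $\psi=\sum_{n\ge0}\psi^n$, where $\norm{\psi^n}_{L^\infty_tL^2_x}\lesssim2^{-n}$ and $I$ splits into $O(4^n)$ intervals on each of which $\psi^n$ is a free wave. Each $\psi^n$ lies in every spectral subspace containing $\psi$. Hence $L^q_tL^b_x$ estimates for free waves with $q>2$ extend to $V^2$.
\item If $\norm{U^{1/2}e^{it\Delta}\Pi_Lf}_{L^2_{t,x}}\le C_2\norm f_2$ for all $f$, and $\norm U_{L^1_tL^\infty_x}\le C_\infty^2$, then
\[
[U]_{I,L}^{1/2}\lesssim C_2\log(2+C_\infty/C_2).
\]
\item We have $\norm{\DD G}_{V^2}\lesssim\norm G_{L^1_tL^2_x}$. If $|G|\le U|g|$ on $I$, then
\[
\norm{\DD(\mathbf 1_I\Pi_LG)}_{V^2}\lesssim[U]_{I,L}^{1/2}\norm{U^{1/2}g}_{L^2_{t,x}(I)}.
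\]
On $\h^d$ we also have $\norm{\DD G}_{V^2}\lesssim\norm G_{L^{q_0'}_{t,x}}$.
\end{enumerate}
\end{lem}

\begin{proof}
Stop each time $e^{-it\Delta}\psi(t)$ has moved by $2^{-n}$ since the previous stop. There are at most $4^n$ stops. Freezing $e^{-it\Delta}\psi$ between stops approximates $\psi$ within $2^{-n}$. The differences of consecutive approximations are the $\psi^n$. Since $\sum2^{-n}4^{n/q}<\infty$ for $q>2$, this proves (1). For (2), sum the bounds $\norm{U^{1/2}\psi^n}_{L^2_{t,x}}\lesssim\min(C_2,2^{-n}C_\infty)$. For (3), estimate $\norm{\int_{I'}e^{-it\Delta}\Pi_LG\,dt}_2$ on each interval $I'$ of a partition by pairing $G$ with a free wave, and sum the squares.
\end{proof}

Theorem \ref{strichartz} and Bernstein's inequality now give, for $2<q<\infty$ and $2<b<\infty$,
\begin{equation}\label{SB}
\norm{\psi_M}_{L^q_tL^b_x}\lesssim M^{\max(0,\frac d2-\frac db-\frac2q)}\norm{\psi_M}_{V^2}.
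\end{equation}

\begin{lem}\label{smallpot}
Let $\eta>0$. If $U=|g|^{p-1}$, or $U=\A_K(|g|^{p-1})$ with any $K\ge\frac12$, then
\[
[U]_{I,1}\lesssim\Big(\sum_MM^{s_c+\eta}\norm{g_M}_{V^2(I)}\Big)^{p-1}.
\]
\end{lem}

\begin{proof}
By H\"older's inequality, $\iint U|\psi|^2\lesssim\norm g_{L^{q_c}_{t,x}}^{p-1}\norm\psi_{L^{q_0}_{t,x}}^2$. Apply \eqref{SB} to $g$, and Theorem \ref{strichartz} with Lemma \ref{V2}(1) to $\psi$.
\end{proof}

\section{Energy increment}\label{secenergy}

Fix $s_c<s<1$ and put
\[
\sigma=\frac{s+s_c}2,\qquad\delta=\frac{\sigma-s_c}5 .
\]
Let $u$ be a smooth solution with $\norm\phi_{H^s}\le B$, where $B\ge2$, and let $I_0$ be a compact interval containing $0$. Let $N$ be a dyadic number with $N^{1-\sigma}\ge B$, and put $\E=N^{2-2\sigma}$. Throughout this section we assume
\begin{equation}\label{HN}\tag{$\mathrm H_N$}
\norm{\Pi_Mu}_{V^2(I_0)}\le M^{-\sigma}\ \text{ for all dyadic }M\ge N,\qquad\sup_{t\in I_0}E(P_Nu(t))\le\E .
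\end{equation}
Proposition \ref{crudeprop} below shows that \eqref{HN} implies
\begin{equation}\label{crude}
\norm{F(u)}_{L^1_tL^2_x(I_0)}+\norm u_{L^{p-1}_tL^{b_c}_x(I_0)}\le N^{C_0},\qquad C_0=C_0(d,p).
\end{equation}

The parameters are chosen in the following order. First $\eps>0$ is small, depending on $d,p,s$. Then the integer $m$ in the definition of $P_L$ is large. Finally $N$ is large. Implicit constants may depend on $\eps$ and $m$, but not on $B$ or $N$. We write $A\lessapprox A'$ for $A\lesssim N^{C\eps}A'$ with $C=C(d,p)$, and we take $\eps$ so small that $C\eps<\delta/2$ each time this occurs. A quantity is \emph{negligible} if it is $O(N^{C-2m\eps})$ with $C=C(d,p)$. We take $m$ so large that all negligible quantities below are $O(N^{-10})$.

\subsection{Main results in the section}
For $N^{1-\delta}\le L\le N^{1-2\eps}$ put
\[
L_k=N^{k\eps}L,\qquad W_L=\A_L(|u|^{p-1}).
\]

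\begin{defn}
An interval $I\subset I_0$ is \emph{$L$-good} if
\begin{equation}\label{good}
\norm{\Pi_Lu}_{V^2(I)}\le N^\eps\E^{1/2}L^{-1}\qquad\text{and}\qquad[W_L]_{I,L}\le N^{-2\delta}.
\end{equation}
\end{defn}

Given $L$, set
\[
v=P_{L_2}u,\qquad R=P_{L_2}F(u)-F(v),\qquad Z=\Delta v-F(v).
\]
Then $\partial_tv=i(Z-R)$, and the energy density of $v$ satisfies
\begin{equation}\label{locallaw}
\partial_te(v)=\dv\re(\overline{\partial_tv}\,\nabla v)+S,\qquad S=\im(\bar RZ).
\end{equation}

\begin{prop}[Local energy increment]\label{local}
If $I$ is $L$-good, then
\begin{gather}
\norm{\DD(\mathbf 1_I\Pi_{L_2}F(u))}_{V^2(I_0)}\lessapprox N^{-2\delta}\E^{1/2}L^{-1},\label{loc1}\\
\norm R_{L^2_{t,x}(I)}^2+\norm{e^{\Delta/L_1^2}S}_{L^1_{t,x}(I)}\lessapprox N^{-2\delta}\E .\label{loc2}
\end{gather}
\end{prop}

\begin{prop}[Conditional global energy increment]\label{global}
Under \eqref{HN},
\begin{gather*}
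\norm{\Pi_{N/2}(u-e^{it\Delta}\phi)}_{V^2(I_0)}\le N^{-\sigma-\delta},\\
\sup_{t\in I_0}|E(P_{N/2}u(t))-E(P_{N/2}\phi)|\le N^{-\delta}\E .
\end{gather*}
\end{prop}

\subsection{Proof of Proposition \ref{local}}\

\noindent{\bf Step 1: Bounds at a fixed time.}
This step uses only \eqref{HN} and \eqref{crude}. By mass conservation and \eqref{symbols}, for $1\le K\le N$,
\begin{equation}\label{fixed}
\norm{\Pi_N^\perp u}_{H^1}\lesssim\E^{1/2},\qquad\norm{\Pi_Ku}_2\lesssim\E^{1/2}K^{-1},\qquad E(P_Ku)\lesssim\E .
\end{equation}
For the potential energy, write $P_Ku=P_KP_Nu+P_KQ_Nu$. The operator $P_K$ is bounded on $L^{p+1}$. Since $\norm{Q_Nu}_2\lesssim N^{-\sigma}$, we also have
\[
\norm{P_KQ_Nu}_{p+1}^{p+1}\lesssim N^{\frac{d(p-1)}2-\sigma(p+1)}=N^{(p-1)(s_c-\sigma)}\E .
\]

Let $\theta=\E^{1/2}L^{s_c-1}$, so that $N^{s_c-\sigma}\le\theta\le N^{-4\delta}$. Then $\norm{\Pi_Lu}_{H^{s_c}}\lesssim\theta$, and Bernstein's inequality gives
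\begin{equation}\label{sup}
\norm{\Pi_L^\perp u}_\infty+\norm v_\infty\lessapprox L^{\frac d2-1}\E^{1/2}=L^{\frac2{p-1}}\theta .
\end{equation}
By \eqref{A1}, $\norm{\A_L(|g|^{p-1})}_\infty\lesssim L^2\norm g_{b_c}^{p-1}$ for any $g$. We use this with $g=\Pi_Lu$ and with $g=u$, and obtain
\begin{equation}\label{Wbounds}
\norm{W_L}_\infty+\norm v_\infty^{p-1}\le L^2,\qquad\norm{W_L}_{L^1_tL^\infty_x(I')}\lesssim L^2\norm u_{L^{p-1}_tL^{b_c}_x(I')}^{p-1}
\end{equation}
for every $I'\subset I_0$. By \eqref{crude}, both $\norm{W_L}_{L^1_tL^\infty_x(I_0)}$ and $\norm u_{V^2(I_0)}$ are at most $N^C$.

\medskip
\noindent{\bf Step 2: Weighted bounds for the high frequencies.}
From now on spacetime norms are taken over $I$. Put
\[
\ell=P_{L_1}u,\qquad h_1=v-\ell,\qquad h_2=u-v,\qquad h=|h_1|+|h_2|,\qquad U=W_L+|u|^{p-1}.
\]
By \eqref{A1}, \eqref{A2} and \eqref{A3},
\begin{equation}\label{dom}
|\ell|^{p-1}+|v|^{p-1}+(\A_{L_1}u)^{p-1}+\A_{L_2}U\lessapprox W_L,\qquad h^{p-1}\lessapprox U .
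\end{equation}

Let $g$ be one of $h_1$, $h_2$, $L^{-2}\Delta h_1$. Then $g$ is obtained from $u$ by a spectral multiplier that is $\lessapprox1$ everywhere, and $O(N^{-2m\eps})$ where $D<L$. So $\norm{\Pi_Lg}_{V^2}\lessapprox\E^{1/2}L^{-1}$, and $\Pi_L^\perp g$ is negligible in $V^2$. Using \eqref{HN} for $M\ge N$, we get
\[
\sum_MM^{s_c+\delta}\norm{g_M}_{V^2}\lessapprox N^{s_c+\delta}\E^{1/2}L^{-1}+N^{s_c+\delta-\sigma}\lesssim N^{-3\delta}.
\]
Since $p-1\ge2$, Lemma \ref{smallpot} gives, for every $K\ge\frac12$,
\begin{equation}\label{highpot}
[\,|h_2|^{p-1}]_{I,1}+[\A_K(|h_2|^{p-1})]_{I,1}\lessapprox N^{-6\delta}.
\end{equation}
Now $U\lessapprox W_L+|h_2|^{p-1}$. Hence \eqref{good} and \eqref{highpot} imply
\begin{equation}\label{weighted}
[U]_{I,L}\lessapprox N^{-2\delta},\qquad\iint U\big(h^2+L^{-4}|\Delta h_1|^2\big)\lessapprox N^{-2\delta}\E L^{-2}.
\end{equation}
In the second estimate, the parts $\Pi_L^\perp g$ contribute a negligible amount because $[U]_{I,1}\le N^C$.

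\medskip
\noindent{\bf Step 3: The Duhamel term and the remainder $R$.}
Since $F$ is a polynomial, \eqref{A3} and \eqref{dom} give
\[
|\nabla^kF(\ell)|\lessapprox L_1^k\,W_L\,\A_{L_1}u\qquad(k\le2m).
\]
By \eqref{highcut} and Step 1, the functions $Q_{L_2}F(\ell)$ and $\Pi_{L_2}F(\ell)$ are therefore negligible in $L^1_tL^2_x\cap L^\infty_tL^2_x$. Moreover $|F(u)-F(\ell)|\lessapprox Uh$. So \eqref{loc1} follows from Lemma \ref{V2}(3) and \eqref{weighted}.

Next, $R=P_{L_2}(F(u)-F(\ell))-(F(v)-F(\ell))-Q_{L_2}F(\ell)$. Hence
\begin{equation}\label{Rpt}
|R|\lessapprox\A_{L_2}(Uh)+W_Lh+|Q_{L_2}F(\ell)|.
\end{equation}
By Cauchy--Schwarz, $(\A_{L_2}(Uh))^2\le\A_{L_2}U\cdot\A_{L_2}(Uh^2)\lessapprox L^2\A_{L_2}(Uh^2)$. With \eqref{Wbounds} and \eqref{weighted}, this proves the bound on $R$ in \eqref{loc2}.

\medskip
\noindent{\bf Step 4: The error in the local conservation law.}
By duality, we have to bound $\iint\varphi\bar RZ$, where $\varphi=e^{\Delta/L_1^2}\varphi_0$, the function $\varphi_0$ is real, and $|\varphi_0|\le1$. Note that $|\nabla^k\varphi|\lesssim L_1^k$. Write $Z=Z_0+Z_1$ with $Z_0=\Delta\ell-F(\ell)$.

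We have $|Z_1|\lessapprox|\Delta h_1|+L^2|h_1|$, so $\iint W_L|Z_1|^2\lessapprox N^{-2\delta}\E L^2$. We use \eqref{Rpt}, the symmetry of the kernel of $\A_{L_2}$, and $\A_{L_2}U\lessapprox W_L$. Up to a negligible term this gives
\[
\iint|R||Z_1|\lessapprox\Big(\iint Uh^2\Big)^{\frac12}\Big(\iint W_L|Z_1|^2\Big)^{\frac12}\lessapprox N^{-2\delta}\E .
\]

For $Z_0$ we need cancellation. Put $\zeta=\varphi Z_0$. Then $|\nabla^k\zeta|\lessapprox L_1^kL^2\A_{L_1}u$ for $k\le2m$, so $Q_{L_2}\zeta$ is negligible in $L^\infty_tL^2_x$. Since $R=F(u)-F(v)-Q_{L_2}F(u)$ and $Q_{L_2}$ is self-adjoint, \eqref{crude} allows us to replace $R$ by $F(u)-F(v)$. By Taylor's formula,
\[
F(u)-F(v)=F_z(\ell)h_2+F_{\bar z}(\ell)\overline{h_2}+O\big((|\ell|+h)^{p-2}h^2\big).
\]
In the two linear terms write $h_2=Q_{L_2}u$, and move $Q_{L_2}$ onto the other factors. Up to conjugation these form a function $G$ equal to $F_z(\ell)\bar\zeta$ or $F_{\bar z}(\ell)\bar\zeta$. It satisfies $|\Delta^mG|\lessapprox L_1^{2m}L^2W_L\A_{L_1}u$, so $Q_{L_2}G$ is negligible in $L^1_tL^2_x$. Thus the linear terms are negligible. Finally, \eqref{dom} gives $|\zeta|(|\ell|+h)^{p-2}\lessapprox L^2U$. By \eqref{weighted}, the quadratic term contributes $\lessapprox N^{-2\delta}\E$. This proves \eqref{loc2}.\qed

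\subsection{Proof of Proposition \ref{global}}
We use Proposition \ref{flux}, whose proof is independent of this section.

\medskip
\noindent{\bf Step 1: A first partition.}
By \eqref{crude} we can divide $I_0$ into at most $N^{C_1}$ intervals, with $C_1=C_1(d,p)$, on each of which
\[
\norm{F(u)}_{L^1_tL^2_x}\le N^{-1},\qquad\norm u_{L^{p-1}_tL^{b_c}_x}^{p-1}\le N^{-3}.
\]
By \eqref{fixed}, \eqref{Wbounds} and Lemma \ref{V2}(3), these intervals are $L$-good for every $L$ in our range.

\medskip
\noindent{\bf Step 2: Merging good intervals.}
Suppose that $L_4\le N^{1-2\eps}$, and let $J$ be a union of at most $N^\delta$ consecutive $L$-good intervals. We claim that $J$ is $L_4$-good.

Apply Duhamel's formula from the left endpoint of $J$, use \eqref{fixed} for the data there, and sum \eqref{loc1} over the intervals. This gives
\[
\norm{\Pi_{L_4}u}_{V^2(J)}\lesssim\E^{1/2}L_4^{-1}+N^{-\delta+C\eps}\E^{1/2}L^{-1}\lesssim\E^{1/2}L_4^{-1},
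\]
which implies the first condition in \eqref{good} at level $L_4$.

For the second condition we apply Proposition \ref{flux} on $J$ to the law \eqref{locallaw}. We take $\mu=e(v)$ and $\nu=\eps/2$, with $(L_1,L_3)$ in place of $(K,L)$. Hypothesis (a) there follows from \eqref{fixed}, and hypothesis (c) follows by summing \eqref{loc2}. For (b), note that the flux is at most $(|\Delta v|+|F(v)|+|R|)|\nabla v|$. By \eqref{A3} and \eqref{Wbounds},
\begin{gather*}
|\Delta v||\nabla v|\lesssim L_3(\mu+\A_{L_3}\mu)+|Q_{L_3}\Delta v||\nabla v|,\\
|F(v)||\nabla v|\lesssim\norm v_\infty^{\frac{p-1}2}\mu\le L\mu,\qquad|R||\nabla v|\lesssim L\mu+L^{-1}|R|^2 .
\end{gather*}
The term $|Q_{L_3}\Delta v||\nabla v|$ is negligible in $L^\infty_tL^1_x$ by \eqref{symbols}. By \eqref{loc2}, the integral of $L^{-1}|R|^2$ over $J\times\h^d$ is at most $\E/L_1$. So the hypotheses hold. Since $L_4\ge C_*L_3^{1+\nu}$ for large $N$, we obtain
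\begin{equation}\label{useflux}
\int_J\!\int(\kappa*\mu)\,|e^{it\Delta}\Pi_{L_4}f|^2\lesssim\E L^{-1}\norm f_2^2,
\end{equation}
where $\kappa$ is the kernel \eqref{kappa} with $K=L_1$.

Lemma \ref{kernelavg} gives
\begin{equation}\label{wkappa}
\A_{L_4}w\lesssim(r_1+L_4^{-1})^{-1-\nu}e^{-r}\lessapprox\kappa .
\end{equation}
By Lemma \ref{pointwise} and \eqref{sup}, it follows that $\A_{L_4}(|v|^{p-1})\lessapprox\E^{\alpha_p/2}\kappa*\mu$. The resulting constant $\E^{1+\alpha_p/2}L^{-1}$ equals $\theta^{(p-1)/2}$ if $d=2$ and $\theta^2$ if $d=3$. In both cases it is at most $N^{-8\delta}$. Also $\A_{L_4}(|v|^{p-1})\lessapprox W_L$ has norm at most $N^C$ in $L^1_tL^\infty_x$. So \eqref{useflux} and Lemma \ref{V2}(2) give
\[
[\A_{L_4}(|v|^{p-1})]_{J,L_4}\lessapprox N^{-8\delta}.
\]
Summing \eqref{highpot} over the intervals gives $[\A_{L_4}(|h_2|^{p-1})]_{J,1}\lessapprox N^{-5\delta}$. Since $u=v+h_2$, we conclude that $[W_{L_4}]_{J,L_4}\le N^{-2\delta}$. The claim follows.

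\medskip
\noindent{\bf Step 3: Iteration.}
Fix an integer $n>C_1/\delta$, and require $(4n+3)\eps\le\delta$. Start with the partition from Step 1 at the level $\frac12N^{1-(4n+2)\eps}\ge N^{1-\delta}$. Apply Step 2 to blocks of $\lfloor N^\delta\rfloor$ intervals, and repeat this $n$ times in all. For large $N$ only one interval is left. Thus $I_0$ is $L$-good with $L=\frac12N^{1-2\eps}$, for which $L_2=N/2$.

Now apply Proposition \ref{local} on $I_0$. The first assertion follows from \eqref{loc1}. The second follows from \eqref{loc2}, because $\frac d{dt}E(v)=\int S\,dx=\int e^{\Delta/L_1^2}S\,dx$.\qed

\section{Morawetz estimates}\label{secmor}

Let $a$ be a smooth real function whose derivatives of orders one to four are bounded. If $\psi$ is a smooth free wave and $\jj=\im(\bar\psi\nabla\psi)$, then
\begin{equation}\label{morid}
\frac d{dt}\int\nabla a\cdot\jj=2\int\nabla^2a(\nabla\psi,\nabla\bar\psi)+\int\nabla\Delta a\cdot\re(\bar\psi\nabla\psi).
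\end{equation}
The last term equals $-\frac12\int\Delta^2a\,|\psi|^2$. For a solution of \eqref{NLS} there is the additional term $\frac{p-1}{p+1}\int\Delta a\,|\psi|^{p+1}$. These identities hold on any complete manifold; see \cite{IS} for the computation.

\subsection{Fast waves and a slowly moving density}
For $0<\nu<1$ and $K\ge1$ put
\begin{equation}\label{kappa}
\kappa(r)=(r_1+K^{-1})^{\nu-1}\vartheta(r),\qquad\vartheta(r)=e^{-r}.
\end{equation}
Then $|\kappa'|\lesssim K\kappa$, and $\A_{K'}\kappa\lesssim\kappa$ for all $K'\ge\frac12$ by Lemma \ref{kernelavg}. Also $e^{\Delta/K^2}\kappa\sim\kappa$, since the heat kernel at time $K^{-2}$ has half of its mass within distance $O(K^{-1})$.

\begin{prop}\label{flux}
Let $1\le K\le L$ and $\E>0$. Suppose that $\mu\ge0$ satisfies $\partial_t\mu=\dv\J+S$ on $I\times\h^d$, and that
\begin{enumerate}
\item[(a)] $\norm\mu_{L^\infty_tL^1_x}\lesssim\E$;
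\item[(b)] $|\J|\lesssim L(\mu+\A_L\mu)+n_1+n_2$, where $\norm{n_1}_{L^1_{t,x}}+\norm{n_2}_{L^\infty_tL^1_x}\lesssim\E/K$;
\item[(c)] $\norm{e^{\Delta/K^2}S}_{L^1_{t,x}}\lesssim\E$.
\end{enumerate}
There is a constant $C_*$ such that, for all $M\ge C_*L^{1+\nu}$,
\[
\int_I\!\int(\kappa*\mu)\,|e^{it\Delta}\Pi_Mf|^2\,dx\,dt\lesssim\frac\E M\norm f_2^2 .
\]
The constants depend only on $\nu$ and on the constants in the hypotheses.
\end{prop}

\begin{proof}
\emph{The weight.} Let $\tau=\tanh\frac r2$ and $a(x,y)=\Phi(r)$, where
\[
\Phi'(r)=\tau(\tau^2+K^{-2})^{\frac{\nu-1}2}.
\]
Recall that $\tau'=\frac12(1-\tau^2)$, $\sinh r=\frac{2\tau}{1-\tau^2}$ and $\coth r=\frac{1+\tau^2}{2\tau}$. Hence
\[
\Phi''=\tfrac12(1-\tau^2)(\nu\tau^2+K^{-2})(\tau^2+K^{-2})^{\frac{\nu-3}2}\sim\kappa,\qquad\Phi'\coth r\ge\frac{\Phi'}{\sinh r}\sim\kappa .
\]
Moreover $\Delta_xa=\Phi''+(d-1)\Phi'\coth r$ is a function of $\tau$ whose $\tau$-derivative is $O((\tau^2+K^{-2})^{\frac{\nu-2}2})$. With \eqref{hess} we obtain
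\begin{equation}\label{weight}
|\nabla_xa|\le1,\qquad\nabla_x^2a\ge c\kappa,\qquad|\nabla_x\nabla_ya|\lesssim\kappa,\qquad|\nabla_x\Delta_xa|\lesssim K\kappa .
\end{equation}

\emph{The interaction functional.} By summing a geometric series, it suffices to treat $f$ with $f=(\Pi_M-\Pi_{2M})f$ and $\norm f_2\le1$. Let $\psi=e^{it\Delta}f$ and $\Psi=\kappa*\mu$, and define
\[
\varphi_0(t,y)=\int\nabla_xa(x,y)\cdot\jj(t,x)\,dx,\qquad\varphi=e^{\Delta/K^2}\varphi_0 .
\]
Then $|\varphi_0|+|\varphi|\lesssim M$. By \eqref{morid}, \eqref{weight} and \eqref{A3},
\begin{equation}\label{phi}
\partial_t\varphi\ge c\,\kappa*|\nabla\psi|^2-CK\,\kappa*(|\psi||\nabla\psi|),\qquad|\nabla\varphi|\lesssim\kappa*(|\psi||\nabla\psi|).
\end{equation}
We have $\norm\kappa_\infty+\norm\kappa_3\lesssim K$, because $d\le3$. The pair $(2,3)$ is admissible, so Theorem \ref{strichartz} and Bernstein's inequality give
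\begin{equation}\label{phicrude}
\norm{\nabla\varphi}_{L^\infty_{t,x}}+\norm{\nabla\varphi}_{L^1_tL^\infty_x}\lesssim KM .
\end{equation}
Now integrate over $I$ the identity
\[
\frac d{dt}\int\mu\varphi=\int\mu\,\partial_t\varphi-\int\J\cdot\nabla\varphi+\int\varphi_0\,e^{\Delta/K^2}S .
\]
The endpoint terms and the last term are $O(\E M)$ by (a) and (c). So are the contributions of $n_1$ and $n_2$, by \eqref{phicrude}. The rest of the flux contributes $O(L\iint\Psi|\psi||\nabla\psi|)$, since $\kappa*\A_L\mu\lesssim\Psi$. After Cauchy--Schwarz we obtain
\begin{equation}\label{gradest}
\iint\Psi|\nabla\psi|^2\lesssim\E M+L^{2+2\nu}\iint\Psi|\psi|^2 .
\end{equation}
The factor $L^{2\nu}$ is needed only in Section \ref{secCH}.

\emph{Removing the gradient.} Let $\Gamma$ be the supremum of $\iint\Psi|\psi|^2$ over all $f$ as above. It is finite, since $\Psi$ is bounded and $I$ is compact. By the spectral theorem,
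\[
D^2\psi=\tfrac52M^2\psi+\tfrac32M^2\psi',
\]
where $\psi'$ is another free wave of the same kind. We integrate by parts and use $|\nabla\Psi|\lesssim K\Psi$ and \eqref{gradest}:
\begin{align*}
\tfrac52M^2\iint\Psi|\psi|^2-\tfrac32M^2\Gamma&\le\re\iint\Psi\bar\psi D^2\psi\\
&\lesssim\iint\Psi(|\nabla\psi|^2+K^2|\psi|^2)\lesssim\E M+L^{2+2\nu}\Gamma .
\end{align*}
Taking the supremum gives $M^2\Gamma\lesssim\E M+L^{2+2\nu}\Gamma$. If $C_*$ is large, then $\Gamma\lesssim\E/M$.
\end{proof}

\subsection{A polynomial spacetime bound}
We use the Morawetz estimate of \cite{IS} in the following form. In the upper half space model, the function $a=-\log x_d$ satisfies $|\nabla a|=1$, $\nabla^2a\ge0$ and $\Delta a=d-1$. The operator $\nabla a\cdot\nabla$ maps $H^1$ to $L^2$. Since $\Delta a$ is bounded, it also maps $L^2$ to $H^{-1}$, and hence $H^{1/2}$ to $H^{-1/2}$. The nonlinear version of \eqref{morid} therefore gives
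\begin{equation}\label{ISmor}
\norm u_{L^{p+1}_{t,x}(I)}^{p+1}\lesssim\norm u_{L^\infty_tH^{1/2}_x(I)}^2 .
\end{equation}

\begin{prop}\label{crudeprop}
If $N$ is large, $N^{1-\sigma}\ge B$ and \eqref{HN} holds, then \eqref{crude} holds and $\norm u_{L^{q_c}_{t,x}(I_0)}\le N^{C_0}$.
\end{prop}

\begin{proof}
Here $C$ depends only on $d$ and $p$. By \eqref{HN} and \eqref{SB}, $\Pi_Nu$ is $O(1)$ in $L^q_{t,x}$ for $p+1\le q\le q_c$, and in $L^p_tL^{2p}_x$. Indeed, none of these norms costs more than $s_c$ derivatives. Also $\norm u_{L^\infty_tH^{s_c}_x}+\norm{\Pi_N^\perp u}_{L^\infty_{t,x}}\le N^C$.

Since $s_c\ge\frac12$, \eqref{ISmor} bounds $u$, and hence $\Pi_N^\perp u$, by $N^C$ in $L^{p+1}_{t,x}$. By interpolation, $\norm u_{L^q_{t,x}}\le N^C$ for $p+1\le q\le q_c$. This range contains $pq_0'$, so $\norm{F(u)}_{L^{q_0'}_{t,x}}\le N^C$.

Theorem \ref{strichartz} and Lemma \ref{V2}(3) now bound $u$ by $N^C$ in $L^2_tL^{b_c}_x$ and in $V^2$. Interpolating the first bound with $L^\infty_tL^{b_c}_x$ controls $u$ in $L^{p-1}_tL^{b_c}_x$. The second bound and \eqref{SB} control $\Pi_N^\perp u$ in $L^p_tL^{2p}_x$, and hence $F(u)$ in $L^1_tL^2_x$.
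\end{proof}

\section{Global well-posedness and scattering on $\h^d$}\label{secgwp}

We now prove Theorem \ref{main}. Data in $\bigcap_kH^k$ give global smooth solutions. This follows from \cite{IS} and persistence of regularity, and it is proved again in Section \ref{seclocal}.

\subsection{Step 1: descent in frequency}
Let $s_c<s<1$, let $u$ be a smooth solution with $\norm\phi_{H^s}\le B$, and let $I_0\ni0$ be compact. Then $\norm{\Pi_Mu}_{V^2(I_0)}\le C_uM^{-1}$ and $E(P_Nu)\le C_u$, with a constant depending on $u$ and $I_0$. So \eqref{HN} holds for all sufficiently large $N$.

By Sobolev embedding and interpolation, $\norm f_{p+1}^{p+1}\lesssim\norm f_{H^{s_c}}^{p-1}\norm f_{H^1}^2$. Hence
\[
\norm{\Pi_{N/2}\phi}_2\lesssim BN^{-s},\qquad E(P_{N/2}\phi)\lesssim B^{p+1}N^{2-2s}.
\]
Since $s>\sigma$, Proposition \ref{global} shows that \eqref{HN} implies $(\mathrm H_{N/2})$ whenever $N>N_0$. Here $N_0$ is a dyadic number of size $CB^C$, with $C=C(d,p,s)$. Therefore
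\begin{equation}\label{HN0}
(\mathrm H_{N_0})\ \text{ holds, and $N_0$ depends only on }B,d,p,s .
\end{equation}
Proposition \ref{crudeprop} gives $\norm u_{L^{q_c}_{t,x}(I_0)}\le N_0^{C_0}$. As $I_0$ is arbitrary, this proves \eqref{polybound} for smooth solutions. The case $s\ge1$ of \eqref{polybound} follows from the case $s<1$.

\subsection{Step 2: rough data}
Let $s>s_c$. Choose $b$ with $\frac2{q_c}+\frac db=\frac d2$, and let $\norm u_{S^s}$ be the norm of $D^su$ in $L^\infty_tL^2_x\cap L^{q_0}_{t,x}\cap L^{q_c}_tL^b_x$. By Sobolev embedding, $\norm u_{L^{q_c}_{t,x}}\lesssim\norm u_{S^s}$. The fractional product rule
\[
\norm{D^s(fg)}_{a}\lesssim\norm{D^sf}_{a_1}\norm g_{a_2}+\norm f_{a_3}\norm{D^sg}_{a_4},\qquad\tfrac1a=\tfrac1{a_1}+\tfrac1{a_2}=\tfrac1{a_3}+\tfrac1{a_4},
\]
holds on $\h^d$ when all exponents lie in $(1,\infty)$; see \cite{CRT} and \cite[Section 2.3]{SY}. It gives
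\begin{equation}\label{product}
\Big\|D^s\prod_{k=1}^pu^{(k)}\Big\|_{L^{q_0'}_{t,x}}\lesssim\sum_k\norm{u^{(k)}}_{S^s}\prod_{l\ne k}\norm{u^{(l)}}_{L^{q_c}_{t,x}}.
\end{equation}

Divide $\R$ into $C(B)$ intervals on which $\norm u_{L^{q_c}_{t,x}}$ is small. Then Theorem \ref{strichartz} and \eqref{product} give $\norm u_{S^s(\R)}\le C(B)$ for smooth solutions with $\norm\phi_{H^s}\le B$. If $u$ and $\tilde u$ are two such solutions, and both have $L^{q_c}_{t,x}$ norm at most $\eta$ on an interval, then on that interval
\[
\norm{D^s(F(u)-F(\tilde u))}_{L^{q_0'}_{t,x}}\lesssim\big(\eta^{p-1}+C(B)\eta^{p-2}\big)\norm{u-\tilde u}_{S^s}.
\]
Choosing $\eta=\eta(B)$ small and iterating, we get $\norm{u-\tilde u}_{S^s(\R)}\le C'(B)\norm{\phi-\tilde\phi}_{H^s}$. By density, every $\phi\in H^s$ has a global solution in $S^s(\R)$, and the same bounds hold. Uniqueness follows by the same subdivision from Theorem \ref{strichartz} and
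\[
\norm{F(u)-F(\tilde u)}_{L^{q_0'}_{t,x}}\lesssim\big(\norm u_{L^{q_c}_{t,x}}+\norm{\tilde u}_{L^{q_c}_{t,x}}\big)^{p-1}\norm{u-\tilde u}_{L^{q_0}_{t,x}}.
\]

\subsection{Step 3: proof of scattering}
By \eqref{product}, $D^sF(u)\in L^{q_0'}(\R\times\h^d)$. By Theorem \ref{strichartz} the integrals in
\[
u_\pm=\phi-i\int_0^{\pm\infty}e^{-it\Delta}F(u(t))\,dt
\]
converge in $H^s$. This completes the proof of Theorem \ref{main}.\qed

\section{General manifolds of nonpositive curvature}\label{secCH}

Let $X$ be as in Theorem \ref{mainCH}. In this section all time intervals have length at most $2$, and constants may depend on $X$. The Sobolev embeddings, the estimates \eqref{A1}--\eqref{A3}, Lemma \ref{kernelavg} and Lemma \ref{V2} (except its last sentence) use only bounded geometry. In Section \ref{secenergy} and in the proof of \eqref{HN0}, the hyperbolic structure entered only through Lemma \ref{pointwise}, Lemma \ref{smallpot}, Proposition \ref{flux} and the bound \eqref{crude}. We prove substitutes for these, and then the local theory.

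We use the following standard consequences of the comparison theorems; see \cite{BGS,CE}. The polar volume element is at least $r^{d-1}\,dr\,d\omega$. The function $r$ is convex on $X\times X$. The function $r^2$ is smooth, and its derivatives of all orders are bounded where $r$ is bounded. Finally,
\begin{equation}\label{comparison}
\nabla_x^2r\ge\frac{1}{r}\ \text{ on }(\nabla_xr)^\perp,\qquad|\nabla^2r|\lesssim1+\frac1r,\qquad|\nabla_x\nabla_yr|\le\frac1r .
\end{equation}

\subsection{A smoothed distance function}
We have no control of the higher derivatives of $r$ at large distances. We therefore smooth at the scale $M^{-1/2}$, where $M$ is the frequency of the wave. This loses $O(M^{-1})$ in convexity and produces fourth derivatives of size $O(M)$. In \eqref{morid} both errors are $O(M)$ per unit time, which is the size of the Morawetz action itself.

Let $\Phi_1$ be the even function with $\Phi_1(0)=0$ and $\Phi_1''=(1+r^2)^{-\frac{1+\nu}2}$.

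\begin{lem}\label{smoothing}
For each $M\ge1$ there is a smooth symmetric function $\fa$ on $X\times X$ such that
\begin{gather*}
|\nabla\fa|+|\nabla^2\fa|+M^{-\frac12}|\nabla^3\fa|+M^{-1}|\nabla^4\fa|\lesssim1,\qquad\nabla^2\fa\ge-CM^{-1},\\
\nabla_x^2\fa\ge c(1+r)^{-1-\nu}-CM^{-1},\qquad|\nabla_x\nabla_y\fa|\lesssim(1+r)^{-1}+M^{-1},
\end{gather*}
and $|\nabla^2(\fa-\Phi_1(r))|\lesssim M^{-1}$ where $r\le3$.
\end{lem}

\begin{proof}
The function $\fa_0=\Phi_1(r)$ is smooth and convex. By \eqref{comparison}, it satisfies the stated bounds on first and second derivatives without the terms $M^{-1}$. We apply the Riemannian convolution of Greene and Wu \cite{GW}. Let $\eta=c_0M^{-1/2}$ with $c_0$ small, let $\omega$ be a smooth nonnegative radial bump of integral one, and put
\[
\fa(z)=\int_{T_z(X\times X)}\fa_0(\exp_z\eta\xi)\,\omega(\xi)\,d\xi .
\]
Let $\gamma$ be a geodesic with $\gamma(0)=z$ and $\dot\gamma(0)=\zeta$. Transport $\xi$ in parallel along $\gamma$, and put $\gamma_\xi(t)=\exp_{\gamma(t)}\eta\xi(t)$. Parallel transport preserves $\omega\,d\xi$, so
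\[
\nabla^2\fa(\zeta,\zeta)=\int\big(\nabla^2\fa_0(\dot\gamma_\xi,\dot\gamma_\xi)+\nabla\fa_0\cdot\ddot\gamma_\xi\big)\Big|_{t=0}\,\omega(\xi)\,d\xi,
\]
where $\ddot\gamma_\xi$ is the covariant acceleration.

The acceleration depends smoothly on $\eta\xi$ and vanishes when $\xi=0$. After parallel transport to $z$, it is therefore a linear function of $\eta\xi$ plus $O(\eta^2|\zeta|^2)$. Also $\nabla\fa_0$ differs from its value at $z$ by $O(\eta)$. Since $\omega$ is even, the second term integrates to $O(\eta^2|\zeta|^2)$.

The map $\zeta\mapsto\dot\gamma_\xi(0)$ is linear, respects the product structure, and differs from parallel transport by $O(\eta)$. This gives the bounds on $\nabla^2\fa$, $\nabla_x^2\fa$ and, by polarization, $\nabla_x\nabla_y\fa$. Where $r\le3$, the first term is also a smooth function of $\eta\xi$ with bounded derivatives. The same cancellation then gives the last assertion.

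Finally, in normal coordinates $\nabla^2\fa$ is an integral of $\nabla\fa_0$ and $\nabla^2\fa_0$ against smooth kernels at scale $\eta$. Each further derivative can be put on the kernels, at the cost of a factor $\eta^{-1}$.
\end{proof}

\subsection{Analogues of the main estimates}
Fix a smooth cutoff $\chi(r)$ equal to $1$ for $r\le1$ and to $0$ for $r\ge2$. From now on $\kappa$ is defined by \eqref{kappa} with $\vartheta(r)=(1+r)^{-1-\nu}$.

\begin{lem}\label{fluxCH}
Proposition \ref{flux} holds on $X$ with this $\kappa$.
\end{lem}

\begin{proof}
For a wave of frequency $M$, use the weight
\[
a=a_0+C\fa,\qquad a_0=\chi(r)(r^2+K^{-2})^{\frac{1+\nu}2},
\]
with $C$ large. We have $|\nabla^ka_0|\lesssim(r+K^{-1})^{1+\nu-k}$ for $1\le k\le3$. By \eqref{comparison}, $\nabla_x^2a_0\ge c\kappa$ where $r\le1$. Since $M\ge L$, Lemma \ref{smoothing} gives
\begin{gather*}
|\nabla_xa|\lesssim1,\qquad\nabla_x^2a\ge c\kappa-CM^{-1},\qquad|\nabla_x\Delta_xa_0|\lesssim K\kappa,\qquad|\Delta_x^2\fa|\lesssim M,\\
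|\nabla_x\nabla_ya|\lesssim\min(K,\,L^\nu\kappa+L^{-1}).
\end{gather*}
Thus the first inequality in \eqref{phi} acquires a term $-CM$. The second becomes
\[
|\nabla\varphi|\lesssim L^\nu\kappa*(|\psi||\nabla\psi|)+M/L .
\]
The bound \eqref{phicrude} holds because $|I|\le2$. The new terms $CM$ and $M/L$ contribute $O(\E M)$ in total, so \eqref{gradest} remains true. The rest of the proof is unchanged.
\end{proof}

The next estimate replaces Theorem \ref{strichartz}. It is an interaction Morawetz estimate of the kind proved in \cite{CKSTT} in $\R^3$ and in \cite{CGT,PV} in $\R^2$. See \cite{HTW} for asymptotically conic manifolds.

\begin{lem}\label{L4}
Let $b_*=8$ if $d=2$ and $b_*=4$ if $d=3$. If $\psi=\Pi_{2M}^\perp\psi$, then
\[
\norm\psi_{L^4_tL^{b_*}_x(I)}\lesssim M^{\frac14}\norm\psi_{V^2(I)}.
\]
Consequently
\begin{equation}\label{CHstr}
\norm\psi_{L^{p+1}_{t,x}}\lesssim M^{\frac{p-1}{p+1}s_c}\norm\psi_{V^2},\qquad\norm\psi_{L^p_tL^{2p}_x}\lesssim M^{s_c}\norm\psi_{V^2}.
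\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{V2}(1) we may assume that $\psi$ is a free wave with $\norm\psi_2=1$. Let $\rho=|\psi|^2$, so that $\partial_t\rho=-2\dv\jj$. For $0<\lambda\le1$ put
\[
a=\chi(r)(r^2+\lambda^2)^{\frac12}+C\fa .
\]
For large $C$, the function $\chi(r)(r^2+\lambda^2)^{1/2}+C\Phi_1(r)$ is a convex nondecreasing function of $r$, and hence convex on $X\times X$. By Lemma \ref{smoothing}, $\nabla^2a\ge-C'M^{-1}$ everywhere, uniformly in $\lambda$.

The functional $\mathcal I=\iint\rho(y)\nabla_xa\cdot\jj(x)\,dx\,dy$ is $O(M)$. By \eqref{morid} and the symmetry of $a$,
\[
\frac{d\mathcal I}{dt}=\frac12\sum_\pm\iint\nabla^2a(\xi^\pm,\overline{\xi^\pm})-\frac12\iint\rho(y)\,\Delta_xa\,\Delta\rho(x),
\]
where
\[
\xi^+=\big(\psi(y)\nabla\psi(x),\ \psi(x)\nabla\psi(y)\big),\qquad\xi^-=\big(\bar\psi(y)\nabla\psi(x),\ -\psi(x)\nabla\bar\psi(y)\big).
\]
The first sum is at least $-CM$, and $\fa$ contributes $O(M)$ to the last integral. Let $\lambda\to0$ and put $k=\Delta_x(\chi(r)r)$. We obtain
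\begin{equation}\label{Qbound}
\int_I\mathcal Q\,dt\le CM,\qquad\mathcal Q=-\iint\rho(y)\,k(x,y)\,\Delta\rho(x)\,dx\,dy .
\end{equation}
The function $r\Delta_xr-(d-1)=\frac12\Delta_xr^2-d$ is smooth and vanishes to second order on the diagonal. Hence, off the diagonal,
\[
\Delta_xk=(d-1)(3-d)r^{-3}\mathbf 1_{r\le1}+O(r^{-1}\mathbf 1_{r\le2}).
\]

If $d=3$, Green's formula gives
\[
\mathcal Q=8\pi\norm\rho_2^2+O\Big(\iint_{r\le2}\frac{\rho(x)\rho(y)}r\Big).
\]
The error is $O(M)$, since $\norm\rho_1=1$ and $\norm\rho_\infty\lesssim M^3$. So $\norm\psi_{L^4_{t,x}}^4\lesssim M$.

If $d=2$, apply Green's formula to $\rho(x)-\rho(y)$ outside a small ball centered at $y$. The boundary terms tend to zero with its radius. After symmetrizing in $x$ and $y$ we get
\[
\mathcal Q=\frac12\iint_{r\le1}\frac{(\rho(x)-\rho(y))^2}{r^3}+O(\norm\rho_2^2).
\]
The embedding $H^{1/2}\subset L^4$, applied on small balls and summed, gives $\norm\rho_4^2\le C\mathcal Q+C\norm\rho_2^2$. Since $\norm\rho_2^2\le\norm\rho_4^{4/3}$, it follows that $\norm\rho_4^2\le C\mathcal Q+C$. Now \eqref{Qbound} gives $\norm\psi_{L^4_tL^8_x}^4\lesssim M$.

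For \eqref{CHstr} with $d=2$, interpolate with the Bernstein bounds in $L^\infty_tL^{2(p-3)}_x$ and in $L^\infty_{t,x}$. For $d=3$ the first bound is what we have just proved. The second follows from it by Bernstein's inequality and H\"older's inequality in time.
\end{proof}

\begin{lem}\label{smallpotCH}
Lemma \ref{smallpot} holds on $X$.
\end{lem}

\begin{proof}
The quantity $[U]_{I,1}^{1/(p-1)}$ is a seminorm in $g$. So let $g=\Pi_{2K}^\perp g$ and $\norm g_{V^2}\le1$, and let $U$ be $|g|^{p-1}$ or $\A_{K'}(|g|^{p-1})$. It suffices to show that $[U]_{I,1}\lesssim K^{(p-1)s_c+C\nu}$ for every small $\nu>0$, with $C=C(d,p)$.

Put $L=K^{1+\nu}$ and $M=C_*L^{1+\nu}$, and let $\norm\psi_{V^2}\le1$. By H\"older's inequality and \eqref{CHstr},
\[
\iint U|\Pi_M^\perp\psi|^2\lesssim M^{(p-1)s_c}.
\]
For $\Pi_M\psi$ we use $\norm g_\infty^{p-3}\lesssim K^{d(p-3)/2}$ and $\frac{d(p-3)}2+d-2=(p-1)s_c$. It remains to prove
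\begin{equation}\label{bilinear}
\iint\big(|g|^2+\A_{K'}(|g|^2)\big)|\Pi_M\psi|^2\lesssim K^{d-2+C\nu}.
\end{equation}

Suppose first that $g$ and $\psi$ are free waves. In this proof only, take the integer in the definition of $P_L$ so large in terms of $\nu$ that $\norm{\nabla Q_Lg}_2+\norm{Q_Lg}_\infty\lesssim K^{-1}$. The density $\mu=|g|^2$ is conserved, and by \eqref{A3} its flux is at most
\[
2|g||\nabla g|\lesssim L(\mu+\A_L\mu)+|g||\nabla Q_Lg|.
\]
So Lemma \ref{fluxCH} applies with $\E=1$, and gives $\iint(\kappa*\mu)|\Pi_M\psi|^2\lesssim K^{-1}$. Moreover,
\[
|g|^2\lesssim\A_L\mu+K^{-2}\lesssim K^{d-1+C\nu}\kappa*\mu+K^{-2}.
\]
The same bound holds for $\A_{K'}(|g|^2)$, because $\A_{K'}\kappa\lesssim\kappa$. This proves \eqref{bilinear} for free waves.

In general, decompose $g$ and $\psi$ by Lemma \ref{V2}(1). The square root of the left side of \eqref{bilinear} is a seminorm in each of $g$ and $\psi$. On the pair $(g^n,\psi^{n'})$ it is at most a constant times
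\[
\min\big(K^{\frac{d-2+C\nu}2}\,2^{-\min(n,n')},\ K^{\frac d2}\,2^{-n-n'}\big).
\]
Summing over $n$ and $n'$ loses only a factor $\log(2+K)$.
\end{proof}

\subsection{Local theory}\label{seclocal}
Let $Y^s(I)$ be the space of $u\in C(I;H^s)$ with
\[
\norm u_{Y^s}^2=\sum_MM^{2s}\norm{u_M}_{V^2(I)}^2<\infty .
\]

\begin{lem}\label{multilinear}
Let $s_c<s'\le s$. There is $\beta>0$ such that
\[
\Big\|\DD\prod_{k=1}^pu^{(k)}\Big\|_{Y^s(I)}\lesssim|I|^\beta\sum_k\norm{u^{(k)}}_{Y^s}\prod_{l\ne k}\norm{u^{(l)}}_{Y^{s'}} .
\]
Any of the factors on the left may be conjugated.
\end{lem}

\begin{proof}
Let $G$ be a product of dyadic pieces $g_1,\dots,g_p$ with frequencies $K_1\ge\dots\ge K_p$ and with $V^2$ norms equal to one. Write $g_l=e^{\Delta/K_l^2}\tilde g_l$. For every $n\ge0$, \eqref{A3} gives
\[
|\Delta^nG|\lesssim K_1^{2n}\,U\,\A_{K_1}\tilde g_1,\qquad U=\prod_{l\ge2}\A_{K_l}\tilde g_l .
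\]
By H\"older's inequality and \eqref{A2}, both $U$ and $\A_{K_1}U$ are at most a constant times $\prod_{l\ge2}U_l^{1/(p-1)}$, where $U_l=\A_{K_l/2}(|\tilde g_l|^{p-1})$.

We interpolate between Lemma \ref{smallpotCH} and the trivial bound $[U_l]_{I,1}\lesssim|I|K_l^{d(p-1)/2}$. This gives $[U_l]_{I,1}\lesssim|I|^\beta K_l^{(p-1)s''}$ for some $\beta>0$ and some $s''<s'$. Also
\[
\iint U(\A_{K_1}\tilde g_1)^2\lesssim\iint(\A_{K_1}U)|\tilde g_1|^2 .
\]
Apply Lemma \ref{V2}(3) to $G$ and to $\Delta^nG$. We obtain
\[
\norm{(\DD G)_M}_{V^2}\lesssim|I|^\beta\min(1,K_1/M)^{2n}\prod_{l\ge2}K_l^{s''}.
\]
Choose $2n>s$. Sum in $K_2,\dots,K_p$ using $s''<s'$, and in $K_1$ and $M$ by Schur's test.
\end{proof}

By the contraction principle, \eqref{NLS} on $X$ is locally well-posed in $H^s$ for $s>s_c$. The solution is unique in $Y^s$ and depends on the data in a locally Lipschitz way. The estimate is linear in the $Y^s$ norm, so a bound in $H^{s'}$, for any $s'\in(s_c,s]$, controls the lifespan and the growth of the $H^s$ norm. In particular, by conservation of mass and energy, data in $\bigcap_kH^k$ give global smooth solutions.

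\subsection{Proof of Theorem \ref{mainCH}}
First let $s_c<s<1$. Let $u$ be a smooth solution with $\norm\phi_{H^s}\le B$, and let $I_0=[-1,1]$. We check that Section \ref{secenergy} applies.

Under \eqref{HN}, the bound \eqref{crude} follows from Sobolev embedding and Bernstein's inequality, together with \eqref{CHstr} for $\Pi_Nu$. Lemma \ref{smallpotCH} replaces Lemma \ref{smallpot}, and Lemma \ref{fluxCH} replaces Proposition \ref{flux}. The proof of Lemma \ref{pointwise} works on $X$ with $w=r_1^{-1-\nu}(1+r)^{-1+\nu}$. By Lemma \ref{kernelavg}, \eqref{wkappa} becomes
\[
\A_{L_4}w\lessapprox\kappa+L^{-1}.
\]
The constant $L^{-1}$ adds at most $C\E L^{-1}\norm f_2^2$ to \eqref{useflux}, because $|I_0|=2$. This is the bound we already had.

Hence Propositions \ref{local} and \ref{global} hold on $X$, and so does \eqref{HN0}. It follows that $\norm u_{L^\infty_tH^{s'}_x(I_0)}\le C(B)$ for $s_c<s'<\sigma$. For $s\ge1$ the same bound follows from any smaller value of $s$. The local theory then bounds $u$ in $Y^s(I_0)$ in terms of $B$, and gives Lipschitz dependence on bounded sets of data. By density these statements extend to all $\phi\in H^s(X)$. Repeating the argument on consecutive unit intervals proves the theorem.\qed

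\end{document}
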